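\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\ep}{\epsilon}
\newcommand{\de}{\partial}
\newcommand{\gb}{\bar g}
\newcommand{\Sp}{S^n_+}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Min-Oo's Conjecture Near the Round Metric and Local Rigidity of All Caps Smaller than a Hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By the positive mass theorem, a metric of nonnegative scalar curvature on $\mathbb R^n$ which is Euclidean outside a compact set is flat. Min-Oo \cite{MO} proposed a spherical counterpart: a compact $n$-manifold with scalar curvature at least $n(n-1)$, whose boundary is totally geodesic and isometric to the unit sphere, should be a hemisphere. Hang and Wang confirmed this for conformally round metrics \cite{HW06} and under a lower Ricci bound \cite{HW09}; other cases are in \cite{Ei}, \cite{HuWu}. Brendle, Marques and Neves \cite{BMN} disproved the conjecture in every dimension $n\geq3$.

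Their counterexample is built in two steps. The first is a small smooth deformation which increases both the scalar curvature and the mean curvature of the boundary. The second makes the boundary totally geodesic again, and it is not small in $C^2$. Two local questions therefore remain. One is whether Min-Oo's conjecture holds for metrics $C^2$-close to the round one. The other is to decide on which smaller caps the round metric is locally rigid. This paper answers both.

Let $\gb$ be the round metric on $S^n\subset\mathbb R^{n+1}$. Put $f=x_{n+1}$, $\Sp=\{f\geq0\}$ and $\Sigma=\de\Sp$. We write $R_g$ for the scalar curvature and $H_g$ for the mean curvature with respect to the outer normal. On a compact domain $\Omega\subset S^n$ we consider metrics with
\begin{equation}\label{e:hyp}
R_g\geq n(n-1)\ \text{ in }\Omega,\qquad g|_{T\de\Omega}=\gb|_{T\de\Omega},\qquad H_g\geq H_{\gb}\ \text{ on }\de\Omega .
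\end{equation}

\begin{thm}[Brendle and Marques \cite{BM}]\label{t:BM}
Let $\Omega=\{f\geq c\}$ with $c\geq 2/\sqrt{n+3}$. A metric which satisfies (\ref{e:hyp}) and is sufficiently close to $\gb$ in $C^2$ is isometric to $\gb$.
\end{thm}

Cox, Miao and Tam \cite{CMT} lowered the threshold for $c$ to a smaller positive number. Miao and Tam \cite{MT} reached the hemisphere under the additional hypothesis that the volume does not decrease. For small caps, Zhang and Zhao \cite{ZZ} recently obtained rigidity with no closeness assumption. As far as we know, Theorem~\ref{t:BM} has remained open for all caps near the hemisphere.

Our main theorem is an upper bound for the area $|\Sigma|_g$ of a minimal boundary.

\begin{thm}\label{t:main}
For each $n\geq3$ there is $\ep_0>0$ with the following property. Let $g$ be a smooth metric on $\Sp$ with $\|g-\gb\|_{C^2}\leq\ep_0$, $R_g\geq n(n-1)$ and $H_g=0$. Then
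\begin{equation}\label{e:main}
|\Sigma|_g+\frac14\int_{\Sp} f\,\big(R_g-n(n-1)\big)\,dV_g\leq|\Sigma|_{\gb},
\end{equation}
and $|\Sigma|_g=|\Sigma|_{\gb}$ only if $g$ is isometric to $\gb$. In particular, Min-Oo's conjecture is true in a $C^2$-neighborhood of $\gb$.
\end{thm}

For $n=3$, area bounds of this kind were known for static metrics \cite{BGH} and for min-max spheres \cite{MN}.

From (\ref{e:main}) we deduce Theorem~\ref{t:BM} for every $c>0$. The domain need not be a cap or convex, and closeness in $C^0$ suffices.

\begin{thm}\label{t:cap}
For each $n\geq3$ and $\delta>0$ there is $\ep>0$ with the following property. Let $\Omega\subset\{f>\delta\}$ be a compact domain with smooth connected boundary. Let $g$ be a smooth metric on $\Omega$ which satisfies (\ref{e:hyp}) and $\sup|g-\gb|\leq\ep$. Then $g=\Phi^*\gb$ for a diffeomorphism $\Phi$ of $\Omega$ which is the identity on $\de\Omega$.
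\end{thm}

The range $c>0$ is optimal, because the first step of \cite{BMN} shows that Theorem~\ref{t:BM} fails for $c=0$. A variant of the second step shows that the $C^2$ norm in Theorem~\ref{t:main} cannot be replaced by any $W^{2,p}$ norm with $p<\infty$.

\begin{thm}\label{t:sharp}
For $n\geq3$ there are smooth metrics $g_i$ on $\Sp$ with $R_{g_i}>n(n-1)$ which agree with $\gb$ to first order along $\Sigma$, are bounded in $C^2$, and converge to $\gb$ in $W^{2,p}$ for all $p<\infty$.
\end{thm}

Let us describe the argument. The method is taken from the work of Chen \cite{Chen} on Escobar's problem, which builds on \cite{Br07} and \cite{BC}. There one subtracts from a metric perturbation the conformal Killing derivative of a vector field tangent to the boundary. The field is chosen so that the remainder $T$ is divergence free and has no mixed components on the boundary. The second variation in the interior then becomes a square. Chen observed that the normal-normal component of $T$ changes the area of the boundary, and that this change has to be followed to second order.

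We solve a nonlinear version of her system and write $g=e^{2\psi}\exp T$ up to a diffeomorphism. We insert this into the functional $\int f(R_g-n(n-1))+2|\Sigma|_g$, which comes from \cite{FM} and \cite{BMN}. The part quadratic in $T$ is
$$-\frac14\int_{\Sp} f\,(|\nabla T|^2+2|T|^2)+\frac14\int_\Sigma T_{\nu\nu}^2 .$$
The boundary term has the unfavorable sign, and the weight $f$ vanishes on $\Sigma$, so no trace inequality for general tensors can control it. We prove one, with constant $1/\sqrt2$, for the tensors produced by this gauge. A second estimate shows that $\psi$ is negligible when $R_g-n(n-1)$ is small in $L^\infty$; this is what fails in Theorem~\ref{t:sharp}. For Theorem~\ref{t:cap} we double the hemisphere, run the Ricci flow for a short time, and show that the equator loses less area than (\ref{e:main}) requires.

The sign of the quadratic form above has a precursor in the positivity of the linearized energy inside the de Sitter horizon, found by Abbott and Deser \cite{AD}. Reducing each spherical harmonic to a single radial function is standard in black hole perturbation theory; see \cite{KI}. The Ricci flow was used to study scalar curvature bounds in the $C^0$ topology in \cite{Si}, \cite{Ba}, \cite{BG}.

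Throughout, $m=n-1$. Norms, derivatives and integrals refer to $\gb$ unless another metric is indicated, and an integral with no domain is taken over $\Sp$. The outer unit normal of $\Sigma$ is $\nu$. We identify symmetric two-tensors with endomorphisms, so that $\exp T$ is a metric. The letter $C$ denotes constants depending only on $n$, unless we say otherwise.

\section{Background}\label{s:back}

The function $f$ satisfies $\nabla^2f=-f\gb$ and $|\nabla f|^2=1-f^2$, and $\nabla f=-\nu$ on $\Sigma$. Hence, for a function $\psi$ and a symmetric two-tensor $B$,
\begin{align}
\int(\langle\nabla\psi,\nabla f\rangle-n\psi f)&=-\int_\Sigma\psi,\label{e:f1}\\
\int f\,(\dv\dv B+\tr B)&=\int_\Sigma B_{\nu\nu}.\label{e:f2}
\end{align}
We call a smooth symmetric two-tensor $T$ on $\Sp$ \emph{admissible} if
$$\tr T=0,\qquad \dv T=0,\qquad T(\nu,X)=0\ \text{ for all }X\in T\Sigma .$$
For such a tensor we set
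$$J(T)=\int f\,(|\nabla T|^2+2|T|^2),\qquad P_{ijk}=\nabla_iT_{jk}-\nabla_jT_{ik}.$$
Commuting derivatives gives $\nabla_i\nabla_jT_{ik}=nT_{jk}$, and so
\begin{equation}\label{e:divdiv}
\dv\dv(T^2)=\nabla_iT_{jk}\nabla_jT_{ik}+n|T|^2 .
\end{equation}

\begin{lemma}\label{l:basic}
Let $T$ be admissible. Then $T_{\nu\nu}$ is orthogonal in $L^2(\Sigma)$ to $1,x_1,\dots,x_n$. Moreover,
\begin{gather}
\int|T|^2\leq CJ(T),\label{e:hardy}\\
J(T)-\int_\Sigma T_{\nu\nu}^2=\int f\,\Big(\frac12|P|^2-m|T|^2\Big).\label{e:codazzi}
\end{gather}
\end{lemma}
\begin{proof}
If $X$ is a conformal Killing field, then $\dv(TX)=0$. The choices $X=\nabla f$ and $X=x_a\nabla f-f\nabla x_a$ give the first assertion. For (\ref{e:hardy}), multiply $\dv(f\nabla f)=1-(n+1)f^2$ by $|T|^2$ and integrate by parts. Finally, (\ref{e:f2}) and (\ref{e:divdiv}) give
$$\int f\,\nabla_iT_{jk}\nabla_jT_{ik}=\int_\Sigma T_{\nu\nu}^2-(n+1)\int f|T|^2 .$$
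Since $\frac12|P|^2=|\nabla T|^2-\nabla_iT_{jk}\nabla_jT_{ik}$, this is (\ref{e:codazzi}).
\end{proof}

\begin{prop}\label{p:exp}
Let $T$ be admissible with $|T|\leq1$, and let $\hat g=\exp T$. Then $\hat g$ has the same volume element as $\gb$. The boundary is minimal for $\hat g$, and its area element is $e^{-T_{\nu\nu}/2}$ times the round one. Furthermore,
$$\Big|R_{\hat g}-nm+\frac14(|\nabla T|^2+2|T|^2)+\dv\Xi\Big|\leq C|T|\,(|\nabla T|^2+|T|^2),$$
where $\Xi$ is a vector field tangent to $\Sigma$ with $|\Xi|\leq C|T|^2|\nabla T|$.
\end{prop}
\begin{proof}
The statements on volume and area hold because $\tr T=0$ and $\nu$ is an eigenvector of $T$ along $\Sigma$.

Let $B=b(T)$, where $b$ is an entire power series. Then $B(\nu,\cdot)$ vanishes on $T\Sigma$. Since $\Sigma$ is totally geodesic for $\gb$,
$$(\dv B)(\nu)=\nabla_\nu B_{\nu\nu}=b'(T_{\nu\nu})\,\nabla_\nu T_{\nu\nu}\quad\text{on }\Sigma .$$
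The case $B=T$ shows that $\nabla_\nu T_{\nu\nu}=0$, so all three expressions vanish. As $\nabla^2f=0$ on $\Sigma$, it follows that $H_{\hat g}=-\dv(e^{-T}\nabla f/|df|_{\hat g})=0$. It also follows that $\Xi=\dv(e^{-T}-1+T-\frac12T^2)$ is tangent to $\Sigma$.

Let $\Gamma$ be the difference of the connections of $\hat g$ and $\gb$. The volume elements agree, so $\Gamma^k_{ki}=0$ and
$$R_{\hat g}=m\tr e^{-T}-\dv\dv e^{-T}+\hat g^{ij}\Gamma^k_{il}\Gamma^l_{jk}.$$
The middle term equals $-\frac12\dv\dv(T^2)-\dv\Xi$. Up to errors of the stated size, the first term is $nm+\frac m2|T|^2$ and the last is $-\frac14|\nabla T|^2+\frac12\nabla_iT_{jk}\nabla_jT_{ik}$. Now use (\ref{e:divdiv}).
\end{proof}

\section{Construction}\label{s:construct}

We first bring a metric near $\gb$ into normal form. After that we describe a deformation which adjusts the normal derivative of a metric at the boundary.

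Let $\D V=\mathcal L_V\gb-\frac2n(\dv V)\gb$ be the conformal Killing operator. Let $\mathcal X$ be the space of $C^{2,1/2}$ vector fields on $\Sp$ which are tangent to $\Sigma$, and let $\mathcal K\subset\mathcal X$ be the kernel of $\D$. The space $\mathcal K$ is finite dimensional and contains $\nabla x_1,\dots,\nabla x_n$.

\begin{prop}\label{p:gauge}
Let $g$ be a smooth metric on $\Sp$ with $\|g-\gb\|_{C^{1,1/2}}\leq\ep$, where $\ep$ is small. There exist a diffeomorphism $\Phi$ of $\Sp$, a smooth function $\psi$ and an admissible tensor $T$ such that
$$g=\Phi^*(e^{2\psi}\exp T),\qquad \int\psi\,x_a=0\quad(1\leq a\leq n),$$
and $\|\Phi-\mathrm{id}\|_{C^2}+\|\psi\|_{C^1}+\|T\|_{C^1}\leq C\ep$.
\end{prop}
\begin{proof}
For small $V\in\mathcal X$, the map $\Phi_V(x)=(x+V)/|x+V|$ is a diffeomorphism of $\Sp$. Let $g_V=\Phi_V^*\gb$, with outer unit normal $\nu_V$. There is a unique way to write $g=e^{2\varphi}g_V(e^{S}\cdot,\cdot)$ with $S$ trace free and $g_V$-symmetric. The map $(V,g)\mapsto(\varphi,S)$ is smooth from $\mathcal X\times C^{1,1/2}$ to $C^{1,1/2}$. No derivative is lost, because the diffeomorphism acts on $\gb$ and not on $g$. For $K\in\mathcal K$ define
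$$\mathcal G(V,K,g)=\Big(\dv_{g_V}S+K,\ \ g_V(S\nu_V,\cdot)|_{T\Sigma},\ \ \Big(\int\varphi\,(x_a\circ\Phi_V)\,dV_{g_V}\Big)_{a\leq n}\Big),$$
where $K$ is regarded as a one-form by means of $\gb$. The values lie in $C^{1/2}\times C^{1,1/2}\times\mathbb R^n$.

The derivative of $\mathcal G$ in $(V,K)$ at $(0,0,\gb)$ is
$$(V,K)\mapsto\Big(-\dv\D V+K,\ \ -\D V(\nu,\cdot)|_{T\Sigma},\ \ \Big(-\frac1n\int x_a\dv V\Big)_{a\leq n}\Big).$$
By Proposition~\ref{p:system} in the Appendix, the first two components can be prescribed, and the kernel is finite dimensional. Adding a combination of the fields $\nabla x_a$ to $V$ then prescribes the third component without changing the others. The implicit function theorem gives a solution of $\mathcal G(V,K,g)=0$ with $\|V\|+\|K\|\leq C\ep$.

The vector field $\tilde K=\Phi_V^*K$ is conformal Killing for $g_V$ and tangent to $\Sigma$. Integration by parts and the boundary condition give
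$$0=\int(\dv_{g_V}S)(\tilde K)\,dV_{g_V}=-\int\langle K,\tilde K\rangle\,dV_{g_V}.$$
Since $|\tilde K-K|\leq C\ep\|K\|_{L^2}$, we conclude that $K=0$.

Thus $V$ solves a quasilinear boundary value problem with smooth coefficients. Its linearization is close to the system of the Appendix, so it is elliptic and satisfies the complementing condition. By \cite{ADN}, $V$ is smooth. We take $\Phi=\Phi_V$, $\psi=\varphi\circ\Phi^{-1}$ and $T=\Phi_*S$.
\end{proof}

The next statement is a simple quantitative form of the gluing construction in \cite{BMN}. Let $\Omega\subset S^n$ be a compact smooth domain, and let $x\geq0$ be a smooth defining function of $\de\Omega$ with $|dx|=1$ on $\de\Omega$. If a metric $g$ equals $\gb$ at every point of $\de\Omega$, then $\gb=g+xQ$ for a smooth tensor $Q$, and
\begin{equation}\label{e:H}
\tr_{\de\Omega}Q=2(H_g-H_{\gb}).
\end{equation}

\begin{prop}\label{p:bend}
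Let $g$ and $Q$ be as above. Suppose that $0<b\leq1$ and
$$\|g\|_{C^2}+\|g^{-1}\|_{C^0}\leq\Lambda,\qquad\|Q\|_{C^2}\leq\Lambda b,\qquad H_g-H_{\gb}\geq b/\Lambda .$$
Then $g^\tau=g+\tau(1-e^{-x/\tau})Q$ agrees with $\gb$ to first order along $\de\Omega$, and $R_{g^\tau}\geq R_g-Cb\tau$ for $0<\tau\leq\tau_0$. Here $C$ and $\tau_0$ depend only on $\Lambda$, $\Omega$ and $x$.
\end{prop}
\begin{proof}
The first assertion is clear. The scalar curvature is affine in the second derivatives of the metric, with principal part $g^{ik}g^{jl}(\nabla_i\nabla_jg_{kl}-\nabla_i\nabla_kg_{jl})$. Therefore
$$\Big|R_{g^\tau}-R_g-\tau^{-1}e^{-x/\tau}\big(|dx|_g^2\tr_gQ-Q(\nabla^gx,\nabla^gx)\big)\Big|\leq Cb\,(e^{-x/\tau}+\tau).$$
By (\ref{e:H}), the coefficient of $\tau^{-1}e^{-x/\tau}$ is at least $b/\Lambda$ on a collar of fixed width. On this collar it absorbs the error $Cb\,e^{-x/\tau}$ when $\tau$ is small. Off the collar, $\tau^{-1}e^{-x/\tau}\leq C\tau$.
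\end{proof}

\section{Main estimates}\label{s:est}

We begin with the trace inequality.

\begin{prop}\label{p:trace}
Every admissible tensor satisfies $\displaystyle\int_\Sigma T_{\nu\nu}^2\leq\frac1{\sqrt2}\,J(T)$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to one spherical harmonic.}
Write $\gb=dr^2+s^2g_{S^m}$ with $0\leq r\leq\frac\pi2$, $s=\sin r$ and $c=\cos r=f$. Let $Y$ run through an orthonormal basis of $L^2(S^m)$ made of spherical harmonics. If $Y$ lies in the space $\mathcal H_\ell$ of harmonics of degree $\ell$, put
$$\pi_YT=\dim\mathcal H_\ell\int_{O(n)}\langle a\cdot Y,Y\rangle_{L^2}\;a\cdot T\;da .$$
These operators preserve admissibility. By Schur's relations they are mutually orthogonal projections for any $O(n)$-invariant inner product. Hence $\sum_YJ(\pi_YT)\leq J(T)$. On $\Sigma$, the function $(\pi_YT)_{\nu\nu}$ is the component of $T_{\nu\nu}$ along $Y$, which vanishes for $\ell\leq1$ by Lemma~\ref{l:basic}. So we may assume that $T=\pi_YT$ and $\ell\geq2$.

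Let $\lambda=\ell(\ell+m-1)\geq2m+2$ and $\mu=\frac{m-1}m(\lambda-m)$. Denote by $Y_a$ the gradient and by $Y_{ab}$ the trace-free Hessian of $Y$ on $S^m$. The divergence of $Y_{ab}$ is $-\mu Y_b$, and the squared $L^2$ norms of $Y_a$ and $Y_{ab}$ are $\lambda$ and $\lambda\mu$.

The tensor $T$ is the image of $Y$ under an $O(n)$-equivariant map. Under $O(n-1)$, the space $\mathcal H_\ell$ contains scalars, vectors and trace-free symmetric two-tensors exactly once each. By Frobenius reciprocity, in an orthonormal frame with $e_0=\de_r$,
$$T_{00}=\alpha Y,\qquad T_{0a}=\beta Y_a,\qquad T_{ab}=-\frac\alpha mY\delta_{ab}+\gamma Y_{ab},$$
where $\alpha,\beta,\gamma$ are bounded smooth functions of $r\in(0,\frac\pi2]$. The boundary condition says that $\beta(\frac\pi2)=0$. With $\alpha_0=\alpha(\frac\pi2)$, we must show that $J(T)\geq\sqrt2\,\alpha_0^2$.

\emph{Step 2: reduction to one radial function.}
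The equation $\dv T=0$ reads
$$s\alpha'=\lambda\beta-nc\alpha,\qquad s\beta'=\frac\alpha m+\mu\gamma-nc\beta .$$
Define
$$u=\frac{\alpha+mc\beta}{\lambda-m},\qquad w=u-\gamma .$$
Then
\begin{equation}\label{e:ode}
\begin{aligned}
s\alpha'&=\lambda\beta-nc\alpha,\\
s\beta'&=\alpha-2c\beta-\mu w,\\
su'&=\beta-cu-(m-1)cw .
\end{aligned}
\end{equation}
We have $s\nabla_aT_{00}=(\alpha-2c\beta)Y_a$ and $s\nabla_aT_{0b}=(\beta-c\gamma)Y_{ab}+\frac1m(nc\alpha-\lambda\beta)Y\delta_{ab}$. Together with (\ref{e:ode}) this gives
$$P_{a00}=\frac{\mu w}s\,Y_a,\qquad P_{0ab}=-\Big(w'+\frac{mc}sw\Big)Y_{ab}.$$
Since $P$ is trace free, $\sum_bP_{abb}=-P_{a00}$. Comparing $P_{abd}$ with its pure trace part, we get $\sum P_{abd}^2\geq\frac2{m-1}\sum P_{a00}^2$. Thus
\begin{equation}\label{e:P}
\frac12\int f|P|^2\geq\lambda\mu\int_0^{\pi/2}cs^m\Big[\Big(w'+\frac{mc}sw\Big)^2+\frac{\lambda-m}{s^2}w^2\Big]dr .
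\end{equation}

Next let $\mathcal B=s^n\big(c\alpha\beta+(\alpha+\lambda c\beta)u\big)$. By (\ref{e:ode}),
$$s^{-m}\mathcal B'=c\Big[\alpha^2-c\alpha\beta+2\lambda\beta^2+\big((\lambda-1)\alpha+(m-1)\lambda c\beta\big)u-2\lambda\mu uw\Big].$$
Here $(\lambda-1)\alpha+(m-1)\lambda c\beta=\lambda\mu u+\frac{\lambda-m}m\alpha$, and $u^2-2uw=\gamma^2-w^2$. Hence
$$\mathcal B'=cs^m\Big[\frac nm\alpha^2+2\lambda\beta^2+\lambda\mu\gamma^2-\lambda\mu w^2\Big].$$
The first three terms in the bracket add up to the integral of $|T|^2$ over $S^m$. It follows that
\begin{equation}\label{e:L2}
\int f|T|^2=\lambda\mu\int_0^{\pi/2}cs^mw^2\,dr+\frac{\alpha_0^2}{\lambda-m}.
\end{equation}
Put $v=s^mw$, $\kappa=\sqrt{\lambda-m}$ and $z=m/\kappa^2\in(0,1)$. From (\ref{e:codazzi}), (\ref{e:P}) and (\ref{e:L2}),
\begin{equation}\label{e:I}
J(T)\geq(1-z)\alpha_0^2+\lambda\mu I,\qquad I=\int_0^{\pi/2}cs^{-m}\Big[(v')^2+\frac{\kappa^2}{s^2}v^2-mv^2\Big]dr .
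\end{equation}

\emph{Step 3: a lower bound for $I$.}
We use $(v')^2+\kappa^2v^2/s^2\geq\kappa(v^2)'/s$ and integrate by parts. There is no boundary term, because $cs^{-m-1}v^2=cs^{m-1}w^2$ and $m\geq2$. Since $-(cs^{-m-1})'=s^{-m-2}(1+mc^2)$, we obtain
$$I\geq\int_0^{\pi/2}s^{m-2}\big[\kappa(1+mc^2)-mcs^2\big]w^2\,dr .$$
As $\sqrt m\leq\kappa$, the bracket is at least $\kappa(1+mc^2-\sqrt m\,c)\geq\frac34\kappa$. Therefore
\begin{equation}\label{e:I2}
I\geq\frac34\,\kappa\int_0^{\pi/2}s^{n+1}w^2\,dr .
\end{equation}

\emph{Step 4: the boundary condition.}
By (\ref{e:ode}), $(s^{n+2}\alpha\beta)'=s^{n+1}(\alpha^2+\lambda\beta^2-\mu\alpha w)$. This has integral zero, since $\beta(\frac\pi2)=0$. With $2\mu\alpha w\leq\alpha^2+\mu^2w^2$ we get
$$\int_0^{\pi/2}s^{n+1}(\alpha^2+2\lambda\beta^2)\,dr\leq\mu^2\int_0^{\pi/2}s^{n+1}w^2\,dr .$$
Also $(s^{2n}\alpha^2)'=2\lambda s^{2n-1}\alpha\beta\leq\sqrt{\lambda/2}\;s^{n+1}(\alpha^2+2\lambda\beta^2)$. Hence
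$$\alpha_0^2\leq\sqrt{\lambda/2}\;\mu^2\int_0^{\pi/2}s^{n+1}w^2\,dr .$$
Combining this with (\ref{e:I2}) and $\mu\leq\kappa^2$, we find
$$\lambda\mu I\geq\frac{3\sqrt2}4\,\frac{\kappa\sqrt\lambda}\mu\,\alpha_0^2\geq\frac{\sqrt\lambda}\kappa\,\alpha_0^2=\sqrt{1+z}\;\alpha_0^2 .$$
The function $1-z+\sqrt{1+z}$ decreases on $[0,1]$ and equals $\sqrt2$ at $z=1$. So (\ref{e:I}) gives $J(T)\geq\sqrt2\,\alpha_0^2$.
\end{proof}

The following lemma is how the pointwise bound on the scalar curvature enters.

\begin{lemma}\label{l:layer}
If $0\leq F\leq b$ on $\Sp$, then for all $\zeta\in H^1(\Sp)$,
$$\int F|\zeta|\leq C\Big(b\int fF\Big)^{1/2}\|\zeta\|_{H^1}.$$
\end{lemma}
\begin{proof}
Let $x$ be the distance to $\Sigma$. On $\{x\geq\frac\pi4\}$ we have $F^2\leq CbfF$, and the Cauchy--Schwarz inequality applies. Along each geodesic segment $0\leq x\leq\frac\pi4$ normal to $\Sigma$,
$$\Big(\int_0^{\pi/4}F\,dx\Big)^2=2\int_0^{\pi/4}F(x)\int_0^xF(y)\,dy\,dx\leq2b\int_0^{\pi/4}xF\,dx,$$
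and $\sup\zeta^2\leq C\int_0^{\pi/4}(\zeta^2+|\de_x\zeta|^2)\,dx$. We integrate over $\Sigma$ and use the Cauchy--Schwarz inequality again.
\end{proof}

\begin{prop}\label{p:main}
Let $g=e^{2\psi}\exp T$, where $T$ is admissible and $\int\psi x_a=0$ for $1\leq a\leq n$. Put $q=e^{2\psi}(R_g-nm)$ and $\mathcal M=\int fq$. Suppose that
$$H_g=0,\qquad 0\leq q\leq\ep,\qquad\|\psi\|_{C^1}+\|T\|_{C^1}\leq\ep .$$
If $\ep$ is small enough, depending on $n$, then
\begin{gather}
\|\psi\|_{H^1}^2\leq C\ep\,(\mathcal M+J(T)),\label{e:psi}\\
|\Sigma|_{\gb}-|\Sigma|_g\geq\frac13\mathcal M+\frac1{30}J(T).\label{e:area}
\end{gather}
\end{prop}
\begin{proof}
Let $\hat g=\exp T$ and $J=J(T)$. The boundary is minimal for both $g$ and $\hat g$, and $\nu$ is $\hat g$-orthogonal to it. Hence $\de_\nu\psi=0$, and $e^{-T}\nabla\psi$ is tangent to $\Sigma$. The conformal change of scalar curvature is
$$q=R_{\hat g}-nm\,e^{2\psi}-2m\dv(e^{-T}\nabla\psi)-m(m-1)|d\psi|_{\hat g}^2 .$$
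By Proposition~\ref{p:exp}, for every $\zeta\in H^1$,
\begin{equation}\label{e:weak}
\begin{aligned}
\int q\zeta={}&2m\int(\langle\nabla\psi,\nabla\zeta\rangle-n\psi\zeta)-\frac14\int(|\nabla T|^2+2|T|^2)\zeta\\
&+\int(\langle Z,\nabla\zeta\rangle+N\zeta),
\end{aligned}
\end{equation}
where $Z=\Xi+2m(e^{-T}-1)\nabla\psi$ and
\begin{align*}
|Z|&\leq C|T|\,(|T||\nabla T|+|\nabla\psi|),\\
|N|&\leq C\ep\,(|\nabla T|^2+|T|^2)+C(|\nabla\psi|^2+\psi^2).
\end{align*}

The Neumann kernel of $\Delta+n$ is spanned by $x_1,\dots,x_n$, and $\psi$ is orthogonal to it. So
$$\|\psi\|_{H^1}\leq C\sup_{\|\zeta\|_{H^1}=1}\int(\langle\nabla\psi,\nabla\zeta\rangle-n\psi\zeta).$$
We estimate the right side by (\ref{e:weak}). Lemma~\ref{l:layer} applies with $b=C\ep$ to
$$F=q+|\nabla T|^2+|T|^2+|\nabla\psi|^2+\psi^2,$$
and $\|Z\|_{L^2}^2\leq C\ep^2J$ by (\ref{e:hardy}). We obtain $\|\psi\|_{H^1}^2\leq C\ep(\mathcal M+J+\|\psi\|_{H^1}^2)$, which proves (\ref{e:psi}).

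Let $\mathcal E=\ep J+J^{1/2}\|\psi\|_{H^1}+\|\psi\|_{H^1}^2$. By (\ref{e:psi}), $\mathcal E\leq C\sqrt\ep\,(\mathcal M+J)$. Taking $\zeta=f$ in (\ref{e:weak}) and using (\ref{e:f1}) and (\ref{e:hardy}), we get
$$\mathcal M\leq-2m\int_\Sigma\psi-\frac14J+C\mathcal E .$$
On the other hand, $\int_\Sigma T_{\nu\nu}=0$, and so
\begin{align*}
2(|\Sigma|_g-|\Sigma|_{\gb})&=2\int_\Sigma\big(e^{m\psi-T_{\nu\nu}/2}-1\big)\\
&\leq2m\int_\Sigma\psi+(1+C\ep)\int_\Sigma\Big(m\psi-\frac12T_{\nu\nu}\Big)^2\\
&\leq2m\int_\Sigma\psi+\frac1{4\sqrt2}J+C\mathcal E .
\end{align*}
The last line uses Proposition~\ref{p:trace} for $T$ and the usual trace inequality for $\psi$. Adding the two estimates gives
$$2(|\Sigma|_{\gb}-|\Sigma|_g)\geq\mathcal M+\frac14\Big(1-\frac1{\sqrt2}\Big)J-C\sqrt\ep\,(\mathcal M+J).$$
Since $\frac14(1-\frac1{\sqrt2})>\frac1{15}$, we obtain (\ref{e:area}).
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

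\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $g=\Phi^*(e^{2\psi}\exp T)$ as in Proposition~\ref{p:gauge}. Since $0\leq R_g-nm\leq C\ep_0$, Proposition~\ref{p:main} applies to $e^{2\psi}\exp T$. The map $\Phi$ preserves $\Sigma$ and is $C^1$-close to the identity, so $f\circ\Phi^{-1}\leq(1+C\ep_0)f$. Hence
$$\int f\,(R_g-nm)\,dV_g=\int(f\circ\Phi^{-1})\,e^{(n-2)\psi}q\leq\frac43\mathcal M,$$
and (\ref{e:main}) follows from (\ref{e:area}). If $|\Sigma|_g=|\Sigma|_{\gb}$, then $\mathcal M=J(T)=0$. Thus $T=0$, and $\psi=0$ by (\ref{e:psi}). This means that $g=\Phi^*\gb$.
\end{proof}

For Theorem~\ref{t:cap} we use the normalized Ricci--DeTurck flow on $S^n$,
\begin{equation}\label{e:flow}
\de_tg=-2E+\mathcal L_Wg,\qquad E=\Ric_g-mg,\qquad W^k=g^{ij}\Gamma^k_{ij},
\end{equation}
where $\Gamma$ is the difference of the connections of $g$ and $\gb$. It differs from the usual Ricci--DeTurck flow by a rescaling of space and time, and $\gb$ is a stationary solution. We need the following known facts.

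\begin{prop}[\cite{Si}; see also \cite{KL}, \cite{BG}]\label{p:flow}
There are $\ep_1>0$ and $t_1\in(0,1]$, depending on $n$, such that the following hold.

(i) A smooth initial metric with $\sup|g(0)-\gb|\leq\ep\leq\ep_1$ gives a smooth solution of (\ref{e:flow}) on $[0,t_1]$, and $|\nabla^k(g(t)-\gb)|\leq C_k\,\ep\,t^{-k/2}$ for all $k\geq0$.

(ii) If a sequence of such initial metrics converges uniformly to $g_0$, then a subsequence of the solutions converges smoothly for $t>0$ to a solution $g(t)$, and $g(t)\to g_0$ uniformly as $t\to0$.

(iii) Let $U\subset S^n$ be open and $U'\Subset U$. A smooth solution on $U\times[-1,t_1]$ with $|g-\gb|\leq C_0\ep_1$ has all its derivatives bounded on $U'\times[-\frac12,t_1]$, by constants independent of the solution.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:cap}]
In this proof $C$ depends on $n$ and $\delta$. Let $U_j=\{|f|<j\delta/4\}$ for $1\leq j\leq4$.

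\emph{Step 1: doubling and smoothing.}
Let $x$ be a defining function of $\de\Omega$ as in Section~\ref{s:construct}. Let $X$ be a smooth field with $|X|\leq C\ep$ which on $\de\Omega$ is the inner unit normal of $g$ minus that of $\gb$. Let $\chi$ be a cutoff function equal to $1$ near $0$. If $\tau$ is small, depending on $g$, the map $\exp(x\chi(x/\tau)X)$ is a diffeomorphism of $\Omega$ which fixes $\de\Omega$ and is $C\ep$-close to the identity in $C^1$. After pulling back by it, we may assume that $g=\gb$ at every point of $\de\Omega$ and that $|g-\gb|\leq C\ep$. Extend $g$ by $\gb$ to $\Sp$, and then by reflection to $S^n$. Call the resulting continuous metric $g_0$.

For small $\eta>0$, the metric $(1-\eta x)g$ on $\Omega$ has mean curvature $H_g+m\eta/2>H_{\gb}$. We apply Proposition~\ref{p:bend} to it and extend in the same way. This gives $C^{1,1}$ metrics which converge uniformly to $g_0$ and satisfy $R\geq nm-o(1)$ almost everywhere. We mollify each of them on $\Sp$ by averaging over rotations near the identity, and reflect again. The loss in the lower bound for $R$ is arbitrarily small, because $R$ is affine in the second derivatives and these are bounded. So $g_0$ is the uniform limit of smooth reflection-symmetric metrics $g_i$ with $g_i=\gb$ on $U_4$ and $R_{g_i}\geq nm-o(1)$.

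\emph{Step 2: the flow.}
Let $g_i(t)$ solve (\ref{e:flow}) with initial value $g_i$, and let $g(t)$ be a limit as in Proposition~\ref{p:flow}(ii). It is reflection symmetric, so $\Sigma$ is totally geodesic and $W$ is tangent to $\Sigma$. From now on, geometric quantities refer to $g(t)$. With $\rho=R-nm=\tr E$ and $\Delta_L$ the Lichnerowicz Laplacian, every solution satisfies
\begin{align}
\de_tE&=\Delta_LE+\mathcal L_WE+2mE,\label{e:E}\\
\de_t\rho&=\Delta\rho+W(\rho)+2m\rho+2|E|^2.\label{e:rho}
\end{align}
The maximum principle, applied to $g_i(t)$, shows that $\rho\geq0$ for $g(t)$. By (i), $\rho\leq C\ep/t\leq\frac1{2t}$ if $\ep$ is small.

Let $\Theta(t)=\int_{S^n}\rho$. Then $\Theta'=\int_{S^n}(2|E|^2+2m\rho-\rho^2)$, and hence
\begin{equation}\label{e:mono}
(t^{1/2}\Theta)'\geq2t^{1/2}\int_{S^n}|E|^2 .
\end{equation}
Fix $t_0\in(0,t_1]$, to be chosen below, and put $\omega=t_0\Theta(t_0)$. The constants that follow do not depend on $t_0$. By (\ref{e:mono}), $\Theta(t)\leq(t_0/t)^{1/2}\Theta(t_0)$ for $t\leq t_0$, and $\int_0^{t_0}t^{1/2}\int_{S^n}|E|^2\leq t_0^{1/2}\Theta(t_0)$. Using the Cauchy--Schwarz inequality, we obtain
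\begin{equation}\label{e:L1}
\int_0^{t_0}\!\!\int_{S^n}\rho\leq2\omega,\qquad\Big(\int_0^{t_0}\!\!\int_{S^n}|E|\Big)^2\leq C\omega .
\end{equation}

\emph{Step 3: estimates near the equator.}
On $U_4$, all time derivatives of $g_i(t)$ vanish at $t=0$. Setting $g_i(t)=\gb$ for $t<0$ therefore gives a smooth solution on $U_4\times[-1,t_1]$. By (iii), $g(t)$ is smooth on $U_3\times[-\frac12,t_1]$ with uniform bounds, and $E=0$ there for $t\leq0$. Now (\ref{e:E}) is a linear parabolic system with controlled coefficients. Interior estimates and (\ref{e:L1}) give
\begin{equation}\label{e:Eloc}
|E|^2+|\nabla E|^2+|\nabla^2E|^2\leq C\omega\quad\text{on }U_2\times[-\tfrac14,t_0].
\end{equation}
We then view (\ref{e:rho}) as a linear equation with source $2|E|^2$, and find in the same way that
\begin{equation}\label{e:rholoc}
\rho\leq C\omega\quad\text{on }U_1\times[0,t_0].
\end{equation}

\emph{Step 4: the area of the equator.}
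Up to diffeomorphisms of $\Sigma$, the induced metric $\sigma$ evolves by $\de_t\sigma=-2E|_{T\Sigma}$, and it is round at $t=0$. By (\ref{e:Eloc}), $|\Ric_\sigma-(m-1)\sigma|\leq C\omega^{1/2}$ for $t\leq t_0$. Let
$$A(t)=|\Sigma|_{g(t)},\qquad B(t)=\int_\Sigma\big(R_\sigma-m(m-1)\big).$$
The Gauss equation gives $R_\sigma-m(m-1)=2\tr_\sigma E-\rho$. So by (\ref{e:rholoc}),
$$A'=-\int_\Sigma\tr_\sigma E=-\frac12B+O(\omega).$$
By the first variation of the total scalar curvature,
$$B'=2\int_\Sigma\Big\langle\Ric_\sigma-\frac12R_\sigma\,\sigma,E\Big\rangle-m(m-1)A'=-2(m-1)A'+O(\omega).$$
Thus $B'=(m-1)B+O(\omega)$ and $B(0)=0$. It follows that $|B|\leq C\omega$ and
\begin{equation}\label{e:A}
\big|A(t_0)-|\Sigma|_{\gb}\big|\leq C\omega .
\end{equation}

\emph{Step 5: conclusion.}
If $\ep/t_0$ is small enough, then by (i) Theorem~\ref{t:main} applies to $g(t_0)$ on $\Sp$. With (\ref{e:A}) it gives $\int_{\Sp}f\rho\leq C\omega$ at time $t_0$. Together with (\ref{e:rholoc}),
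$$\Theta(t_0)\leq\frac8\delta\int_{\Sp}f\rho+\int_{U_1}\rho\leq C_*t_0\,\Theta(t_0),$$
where $C_*$ depends only on $n$ and $\delta$. We choose first $t_0<1/C_*$, and then $\ep$. This forces $\omega=0$.

By (\ref{e:L1}), $E=0$ for $0<t\leq t_0$, so the metrics $g(t)$ on $\Sp$ are all isometric. By (\ref{e:A}) and Theorem~\ref{t:main}, they are isometric to $\gb$. As $t\to0$, a subsequence of these isometries converges to a distance-preserving bijection $\Phi:(\Sp,g_0)\to(\Sp,\gb)$.

By the Myers--Steenrod theorem, $\Phi$ is a smooth isometry away from $\de\Omega$. The set $\Sp\setminus\Omega$ is connected because $\de\Omega$ is. On this set $\Phi$ is the restriction of an element of $O(n)$, which we may take to be the identity. Then $\Phi$ maps $\Omega$ to itself and fixes $\de\Omega$. Its components satisfy $\nabla_g^2\Phi^I=-\Phi^Ig$ in the interior of $\Omega$, so they are smooth up to the boundary. Hence $g=\Phi^*\gb$.
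\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
The first step of \cite{BMN} provides a smooth family of metrics $g_t$ on $\Sp$ with $g_0=\gb$ and $g_t=\gb$ at every point of $\Sigma$. At $t=0$ it satisfies $\de_tR_{g_t}=0$ and $\de_t^2R_{g_t}>0$ on $\Sp$, and $\de_tH_{g_t}>0$ on $\Sigma$. So there is $a>0$ such that $R_{g_t}\geq nm+at^2$ and $H_{g_t}\geq at$ for small $t>0$.

Apply Proposition~\ref{p:bend} to $g_t$ with $x=f$, $b=t$ and $\tau=\theta t$. The constant $\Lambda$ is independent of $t$. The resulting metrics $\tilde g_t$ have
$$R_{\tilde g_t}\geq nm+(a-C\theta)t^2>nm$$
for a fixed small $\theta$. They agree with $\gb$ to first order along $\Sigma$. Finally, $\|\tilde g_t-\gb\|_{C^1}\leq Ct$ and $|\nabla^2\tilde g_t|\leq Ct+C\theta^{-1}e^{-f/(\theta t)}$. Letting $t\to0$ gives the required sequence.
\end{proof}

\vskip 1em
\noindent\textbf{\Large Appendix: The linear system on $S^n_+$}
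\vskip 1em

We record the solvability statement used in Proposition~\ref{p:gauge}. It is the H\"older space version of the result in the appendix of \cite{Chen}; see also \cite{BC}.

\begin{prop}\label{p:system}
Let $F$ be a $C^{1/2}$ one-form on $\Sp$ and $G$ a $C^{1,1/2}$ one-form on $\Sigma$. There exist $V\in\mathcal X$ and $K\in\mathcal K$ such that
$$\dv\D V=F+K\ \text{ in }\Sp,\qquad\D V(\nu,\cdot)|_{T\Sigma}=G\ \text{ on }\Sigma .$$
The field $K$ is unique, and $V$ is unique modulo $\mathcal K$.
\end{prop}
\begin{proof}
Let $V$ be tangent to $\Sigma$. Since $\Sigma$ is totally geodesic, integration by parts gives
$$\frac12\int|\D V|^2=\int\Big(|\nabla V|^2+\frac{n-2}n(\dv V)^2-m|V|^2\Big).$$
By Rellich's theorem, $\|V\|_{H^1}\leq C\|\D V\|_{L^2}$ if $V$ is also orthogonal to $\mathcal K$.

There is exactly one $K\in\mathcal K$ for which the functional
$$L(X)=\int_\Sigma G(X)-\int(F+K)(X)$$
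vanishes on $\mathcal K$, and this vanishing is necessary for solvability. The Lax--Milgram theorem then gives an $H^1$ field $V$ tangent to $\Sigma$, unique modulo $\mathcal K$, such that $\frac12\int\langle\D V,\D X\rangle=L(X)$ for all $H^1$ fields $X$ tangent to $\Sigma$.

The operator $-\dv\D$ has the positive symbol $|\xi|^2+\frac{n-2}n\,\xi\otimes\xi$. On a half-space, the homogeneous boundary conditions are $V_n=0$ and $\de_nV_a=0$ for $a<n$. A solution $e^{i\xi'\cdot x'}v(x_n)$ with $\xi'\neq0$ and $v$ decaying extends by reflection to a bounded solution on $\mathbb R^n$, so it vanishes. This is the complementing condition. Elliptic regularity and the Schauder estimates of \cite{ADN} give $V\in C^{2,1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} L. F. Abbott and S. Deser, \emph{Stability of gravity with a cosmological constant}, Nuclear Phys. B 195 (1982).

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

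\bibitem{Ba} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BGH} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984).

\bibitem{Br07} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007).

\bibitem{BC} S. Brendle and S. S. Chen, \emph{An existence theorem for the Yamabe problem on manifolds with boundary}, J. Eur. Math. Soc. 16 (2014).

\bibitem{BM} S. Brendle and F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. 88 (2011).

\bibitem{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

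\bibitem{Chen} S. S. Chen, \emph{Conformal deformation to scalar flat metrics with constant mean curvature on the boundary in higher dimensions}, arXiv preprint (2009).

\bibitem{CMT} G. Cox, P. Miao and L.-F. Tam, \emph{Remarks on a scalar curvature rigidity theorem of Brendle and Marques}, Asian J. Math. 17 (2013).

\bibitem{Ei} M. Eichmair, \emph{The size of isoperimetric surfaces in 3-manifolds and a rigidity result for the upper hemisphere}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{FM} A. E. Fischer and J. E. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).

\bibitem{HW06} F. Hang and X. Wang, \emph{Rigidity and non-rigidity results on the sphere}, Comm. Anal. Geom. 14 (2006).

\bibitem{HW09} F. Hang and X. Wang, \emph{Rigidity theorems for compact manifolds with boundary and positive Ricci curvature}, J. Geom. Anal. 19 (2009).

\bibitem{HuWu} L.-H. Huang and D. Wu, \emph{Rigidity theorems on hemispheres in non-positive space forms}, Comm. Anal. Geom. 18 (2010).

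\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{KI} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Progr. Theoret. Phys. 110 (2003).

\bibitem{MN} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. 161 (2012).

\bibitem{MT} P. Miao and L.-F. Tam, \emph{Scalar curvature rigidity with a volume constraint}, Comm. Anal. Geom. 20 (2012).

\bibitem{MO} M. Min-Oo, \emph{Scalar curvature rigidity of certain symmetric spaces}, in Geometry, Topology, and Dynamics (Montreal, 1995), CRM Proc. Lecture Notes 15, Amer. Math. Soc., 1998.

\bibitem{Si} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem{ZZ} Y. Zhang and B. Zhao, \emph{Scalar curvature rigidity of small spherical caps with arbitrary fill-ins}, arXiv:2610.18413 (2026).

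\end{thebibliography}

\end{document}
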